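\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Gm}{\mathrm{G}_m}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem*{corx}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

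\title[Exponential equations and quasiminimality]{Exponential equations and quasiminimality of the two-sorted complex exponential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We combine tropical geometry, o-minimality and pluripotential theory to study two problems of Zilber:
\begin{itemize}
\item[(1)] Does a system of exponential-polynomial equations which is not overdetermined have a complex solution?
\item[(2)] Is every subset of $\C$ definable from polynomials and the exponential function countable or cocountable?
\end{itemize}
We answer (2) positively for the exponential viewed as a map between two copies of the complex field, each with its full field structure. The proof rests on a positive answer to (1) for a class of varieties which contains every simple product $X\times W$, with no restriction on the additive factor $X$. No blurring of the exponential and no transcendence conjecture is used.
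\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article is about two problems on the complex exponential function, both raised by Zilber \cite{Z05}.
\begin{itemize}
\item[(1)] Does every \emph{free} and \emph{rotund} algebraic subvariety of $\C^n\times\Gm^n$ contain an \emph{exponential point} $(z,e^z)$?
\item[(2)] Is $(\C,+,\times,\exp)$ \emph{quasiminimal}, that is, is every definable subset of $\C$ countable or cocountable?
\end{itemize}
They are global counterparts of the problems studied by Jaoui and Kirby \cite{JK}. That article concerns germs of functions defined implicitly by exponential equations. It analyses them in the theory of the \emph{blurred} exponential, where $w=e^z$ is only required up to a factor from a dense field of constants. After blurring, both problems have positive answers \cite{K19}. For the exponential itself one has to hit a discrete set, and local arguments no longer suffice. Our aim is to remove the blurring for all systems in which the arguments and the values of the exponential are kept apart.

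\subsection{Some history}
Bays and Kirby \cite{BK} proved that a positive answer to (1) implies a positive answer to (2). The main published cases of (1) depend on the projection $X$ of the variety to $\C^n$. Brownawell and Masser \cite{BM} treated $X=\C^n$, see also \cite{AKM}, and Mantova and Masser \cite{MM} treated curves. Gallinaro \cite{Gal}, extending work of Zilber \cite{Z02}, treated products $X\times W$ with $X$ linear. See \cite{AG} for a survey.

From the linear case, Gallinaro and Kirby \cite{GK} deduced the quasiminimality of the two-sorted structure in which $\exp$ maps the complex \emph{vector space} $\C$ to the complex field. They point to two things which separate this structure from that of (2): the first sort has no multiplication, and the two sorts are not identified. That some property special to the exponential is needed is shown by Dembner's entire function violating quasiminimality \cite{Dem26}.

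\subsection{Quasiminimality}
Our first result removes the first of these two restrictions.

\begin{thmx}[Theorem \ref{thmA}]\label{introA}
The two-sorted structure
$$(\C,+,\times)\xrightarrow{\ \exp\ }(\C,+,\times)$$
is quasiminimal: every subset of either sort which is definable with parameters is countable or cocountable.
\end{thmx}

In this structure one can write all equations
\begin{equation}\label{eq-intro}
Q\big(e^{p_1(z)},\ldots,e^{p_r(z)}\big)=0
\end{equation}
with $Q,p_1,\ldots,p_r$ complex polynomials, together with all polynomial equations in $z$, and quantify over them at will.

\begin{corx}[Corollary \ref{cor-one}]
The complex field expanded by all the relations \eqref{eq-intro}, for instance by $e^x+e^y=1$, is quasiminimal. If a finite system of such equations and of polynomial equations in $(t,z)\in\C\times\C^n$ has a solution for every $t$ in some disc, then it has one for all but countably many $t\in\C$.
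\end{corx}

\subsection{Exponential points on simple varieties}
Let $V\subset\C^n\times\Gm^n$ be an irreducible variety, with coordinates $(z,w)$. For a subspace $A\subset\Q^n$ of dimension $|A|$, let $z_A=(m\cdot z)$ and $w_A=(w^m)$, where $m$ runs through a basis of $A\cap\Z^n$. Let $V_A$ be the Zariski closure of the image of $V$ under $(z_A,w_A)$. We use the same notation for subvarieties of $\C^n$ or of $\Gm^n$. The variety $V$ is
\begin{itemize}
\item \emph{free} if no $m\cdot z$ and no $w^m$ with $m\neq0$ is constant on $V$,
\item \emph{rotund} if $\dim V_A\geq|A|$ for all $A$,
\item \emph{simple} if it is free, $\dim V=n$, and $\dim V_A>|A|$ for $0\neq A\neq\Q^n$.
\end{itemize}
Simple varieties are the square systems with no square subsystem. Let $X$ be the closure of the projection of $V$ to $\C^n$, and let $W\subset\Gm^n$ be a component of the fibre over a very general point of $X$. We call $V$ \emph{fibrewise rotund} if $X\times W$ is rotund.

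\begin{thmx}[Theorem \ref{thmB}]\label{introB}
The exponential points of a simple and fibrewise rotund variety are Zariski dense.
\end{thmx}

The theorem applies to every simple product $X\times W$. It also applies to every simple $V$ such that $\dim X_A=\min(\dim X,|A|)$ for all $A$, since always $\dim W_A\geq|A|-\dim X$. So it contains the simple cases of \cite{BM,MM,Gal}.

We do not settle (1) or (2) in full. Theorem \ref{introB} does not treat varieties which are not simple, and these are not needed for Theorem \ref{introA}. Fibrewise rotundity lets us look for solutions whose coordinates $z_j$ grow like powers of a single parameter. Iterated exponentials can force one coordinate to be exponentially larger than another, and our method does not reach that case.

\subsection{From blurred solutions to exact ones}
The proof of Theorem \ref{introB} has four steps. Section 3 solves the tropical form of the equations $|w_j|=|e^{z_j}|$ by a topological argument. Section 4 finds a large anisotropic box in which the number of blurred solutions has the largest possible order. Section 5 shows that degenerate approximate solutions lie very close to a small number of hypersurfaces. Section 6 cuts these hypersurfaces out and removes the blurring one equation at a time.

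Several ideas come from elsewhere. Tropical methods for exponential sums go back to Kazarnovskii \cite{Kaz} and were brought to problem (1) in \cite{Gal}. Section 3 uses the half-space transform of \cite{KS} and Brylinski's Radon transform \cite{Bry}. The descent in Lemma \ref{lem-linear} is modelled on valuated matroid intersection \cite{Mur}. Section 5 combines the determinant method \cite{BP,PW}, in the approximate form of Habegger \cite{Hab}, with derivations attached to generic points as in \cite{Wil}. Section 7 adapts the strategy of \cite{BK,GK}.

\section{Preliminaries on rotund varieties}

Varieties are irreducible. A change of basis of $\Z^n$ acts on $z$ and $w$ simultaneously and preserves exponential points.

\subsection{The Ax--Schanuel theorem}

\begin{fact}[{\cite[Theorem 3]{Ax}}]\label{fact-Ax}
Let $\Delta$ be a set of derivations of a field of characteristic zero, with common constants $\mathcal C$. Let $x,y$ be $n$-tuples with $y_j\neq0$ and $Dy_j=y_jDx_j$ for all $D\in\Delta$, and let $u$ be any tuple. Put $A=\{m\in\Q^n: m\cdot x\in\mathcal C\}$. Then
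$$\td(x,y,u/\mathcal C)\geq n-|A|+\mathrm{rank}\,(Dx,Du)_{D\in\Delta}.$$
\end{fact}

Ax's statement has no $u$, but adding $u$ raises the transcendence degree by at least as much as the rank.

\begin{lem}\label{lem-forms}
Let $F/F_0$ be an extension in characteristic zero, $z\in F^n$ and $w\in\Gm^n(F)$. If $\td(z_A,w_A/F_0)\geq|A|$ for all $A$, then the forms $\theta_j=dz_j-dw_j/w_j$ are linearly independent in $\Omega^1(F/F_0)$.
\end{lem}

\begin{proof}
We may assume $F=F_0(z,w)$. Let $N=\td(F/F_0)$ and let $r$ be the rank of the $\theta_j$. The derivations which annihilate them form a space of dimension $N-r$, and are determined by their values on $z$. Fact \ref{fact-Ax} gives $N-\td(\mathcal C/F_0)\geq n-|A|+N-r$. Since $z_A$ and $w_A$ are constant, $\td(\mathcal C/F_0)\geq|A|$. Hence $r\geq n$.
\end{proof}

\subsection{Tropical varieties}
Let $W\subset\Gm^n$ have dimension $k$, put $d=n-k$, and write $\Log w=(\log|w_j|)_j$. The \emph{tropical variety} $\Sigma(W)$ is the unique finite union of rational polyhedral cones at bounded Hausdorff distance from $\Log W$. It is the support of a fan of pure dimension $k$. It is compatible with products and with the projections $W\to W_A$, and it does not change if $W$ is replaced by a dense open subset or by a conjugate under $\mathrm{Aut}(\C)$. See \cite{MS}.

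A \emph{cone of $W$} is a $k$-dimensional rational polyhedral cone $\sigma\subset\Sigma(W)$. We put $z_\sigma=z_{\sigma^\perp}\in\C^d$. A variety $X\subset\C^n$ of dimension $d$ is \emph{transverse} to $\sigma$ if $z_\sigma$ is dominant on $X$. In that case $X\times W$ is rotund, because
$$\dim X_A\geq|A\cap\sigma^\perp|\quad\text{and}\quad\dim W_A\geq|A|-|A\cap\sigma^\perp|.$$

Give the coordinates weights $\lambda\in\Q^n$. Let $w$ be a generic point of $W$ over a countable field of definition. Let $W^{(\nu)}$ be the locus of the coordinates of $w$ of weight $\nu$, over the algebraic closure of the field generated by those of smaller weight. Put
$$\gr_\lambda W=\prod_\nu W^{(\nu)}.$$
Its tropical variety does not depend on $w$. For small $\varepsilon>0$, the varieties $\gr_{\lambda+\varepsilon\mu}W$ and $\gr_\mu\gr_\lambda W$ have the same tropical variety.

\begin{lem}\label{lem-gr}
Fix a fan structure on $\Sigma(W)$. Then $\Sigma(\gr_\lambda W)$ is a finite union of cones, each contained in $\lim_{R\to\infty}R^{-\lambda}\tilde\sigma$ for a maximal cone $\tilde\sigma$ of the fan. If $\lambda\in\Z^n$, the convergence has rate $O(1/R)$ on bounded sets.
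\end{lem}

\begin{proof}
Divide the coordinates of weight $\nu$ by $s_\nu$, where the ratios of successive $s_\nu$ tend to infinity. A cone $\tilde\sigma$ then converges to $\prod_\nu\tilde\sigma^{(\nu)}$, where $\tilde\sigma^{(\nu)}$ is the weight $\nu$ projection of the part of $\tilde\sigma$ on which the coordinates of smaller weight vanish. This limit does not depend on the $s_\nu$, and the error is bounded by a constant times the largest inverse ratio.

Given $x_\nu\in\Sigma(W^{(\nu)})$, choose a generic point of $W$ one weight at a time, so that its coordinates of weight $\nu$ have $\Log$ equal to $s_\nu x_\nu+o(s_\nu)$, with $s_\nu$ much larger than all previous choices. This shows that $(x_\nu)_\nu$ lies in one of the limit cones.
\end{proof}

\section{Intersections with tropical varieties}

\begin{Prop}\label{prop-trop}
Let $X\times W$ be rotund of dimension $n$, and write $\Sigma(W)$ as a finite union of cones of $W$. For one of these cones $\sigma$, the variety $X$ is transverse to $\sigma$ and $\{z\in X:\re z\in\sigma\}$ is Zariski dense in $X$.
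\end{Prop}

Put $d=\dim X$ and $k=\dim W$. Cohomology has rational coefficients, functors are derived, and we use the perverse $t$-structure of \cite{BBD}. We repeatedly use two elementary facts about a closed half-plane, or a punctured closed disc. Locally constant sheaves on it have no cohomology with compact support. Algebraically constructible sheaves on it have no $H^2_c$.

\subsection{Half-spaces}

\begin{fact}[\cite{Bry}, {\cite[Chapter IV]{KW}}]\label{fact-Radon}
Let $p,q$ be the projections from the incidence variety to $\mathbb P^N$ and to its dual. If $\mathcal P$ is perverse on $\mathbb P^N$, then the perverse cohomology sheaves of $q_*p^*\mathcal P$ in degrees other than $N-1$ are constant.
\end{fact}

\begin{lem}\label{lem-X}
Let $z:X\to\C^N$ be a morphism with fibres of dimension at most $g$, and let $j\geq1$. The $s\in\C^N\setminus\{0\}$ such that $H_c^{d+g+j}(\{\re(s\cdot z)\geq0\})\neq0$ lie in an algebraic cone of codimension at least $j$.
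\end{lem}

\begin{proof}
The complex $\mathcal P=z_!\Q[d+g]$, extended by zero to $\mathbb P^N$, lies in perverse degrees $\leq0$. The group in question is $H^j_c$ of $q_*p^*\mathcal P$ on the half-plane $\re c\geq0$ of the line $\ell_s$ formed by the hyperplanes $\{s\cdot z=c\}$. By Fact \ref{fact-Radon} we may replace $q_*p^*\mathcal P$ by its perverse truncation in degrees $\leq N-1$, whose cohomology sheaves satisfy $\dim\mathrm{supp}\,\mathcal H^l\leq N-1-l$.

If the group is nonzero, then either $\ell_s$ meets the support of $\mathcal H^j$, or $\ell_s$ is contained in the closure of the support of $\mathcal H^{j-1}$. The lines $\ell_s$ are the fibres of a map to $\mathbb P^{N-1}$. So in both cases $[s]$ is confined to a set of dimension at most $N-1-j$.
\end{proof}

Now suppose that $W$ is smooth and locally closed in $\Gm^n$. Choose a smooth compactification whose boundary $\bigcup D_l$ has simple normal crossings, and Hermitian norms $\|s_l\|$ for the sections defining the $D_l$. Put $r_l=-\mathrm{ord}_{D_l}(w)\in\Z^n$ and, for a large constant $C$,
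$$t_l=\max(0,-\log\|s_l\|-C),\qquad\pi=\sum_lt_lr_l.$$
The map $t=(t_l)$ is proper, and by Ehresmann's theorem it is a trivial fibration over each open face of the orthant. Moreover $\pi-\Log$ is bounded. Hence $\pi(W)=\Sigma(W)$. Also, for $s\in\R^n$, the complex $(s\cdot\pi)_!\Q$ is constant on each of the two open half-lines, and $H_c^*(\{s\cdot\pi\leq0\})$ depends only on the signs of the numbers $s\cdot r_l$.

A \emph{flat} is a subspace of $\Q^n$ cut out by some of the equations $s\cdot r_l=0$. There are finitely many.

\begin{lem}\label{lem-W}
Let $s\in\R^n\setminus\{0\}$ and let $A$ be the smallest flat with $s\in A_\R$. If the fibres of $w_A$ on $W$ have dimension at most $f$, then $H^q_c(\{s\cdot\pi\leq0\})=0$ for $q>k+f$.
\end{lem}

\begin{proof}
Choose a second normal crossings compactification, on which $w_A$ extends to a morphism to $(\mathbb P^1)^{|A|}$. Let $D$ be the preimage of the boundary of $\Gm^{|A|}$. Without changing the signs of the $s\cdot r_l$, we may take $s\in A\cap\Z^n$ such that $w^s$ has nonzero order along every component of $D$.

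The complex $\mathcal P=(w_A)_!\Q[k+f]$ lies in perverse degrees $\leq0$. By Artin vanishing, so does its direct image $s_*\mathcal P$ under the affine map $s:\Gm^{|A|}\to\Gm$. The cone of $s_!\mathcal P\to s_*\mathcal P$ is locally constant. Indeed, near a point of $D$ the function $w^s$ is a monomial in suitable boundary coordinates, with nonzero exponent in some coordinate $x$. The flow of $x\partial_x$ preserves the boundary strata and lifts the multiplication flow on $\Gm$. So the cone is the proper direct image of a complex on $D\times\Gm$ which is locally constant along $\Gm$. It follows that
$$H^q_c(\{|w^s|\leq c\})=0\qquad\text{for all }c>0\text{ and }q>k+f.$$
For suitable $c$ and $c'$ we have $\{s\cdot\pi\leq0\}\subset\{|w^s|\leq c\}\subset\{s\cdot\pi\leq c'\}$. Restriction from the last set to the first is an isomorphism on $H_c^*$. The lemma follows.
\end{proof}

\subsection{A linking argument}

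\begin{lem}\label{lem-link}
Let $X\times W$ be rotund of dimension $n$. Every nonempty Zariski open subset $X^\circ$ of $X$ has a compact subset whose real part meets $\Sigma(W)+c$ for all small $c\in\R^n$.
\end{lem}

\begin{proof}
By Lemma \ref{lem-forms}, at a generic point $(z_0,w_0)$ the tangent space of $X$ and the logarithmic tangent space of $W$ are complementary. Shrink $W$ so that this holds at $(z_0,w)$ for all $w\in W$. Then, for every $A$, the fibres of $w_A$ have dimension at most $f_A=k-|A|+\dim X_A$. Construct $\pi$. Shrink $X^\circ$ so that it is smooth and, for each flat $A$, the fibres of $z_A$ have dimension at most $g_A=d-\dim X_A$. Note that $f_A+g_A=n-|A|$.

Put $U=X^\circ\times W$ and $u=\re z-\pi(w)$. For $s\in S^{n-1}$, put $\phi=s\cdot\re z$ and $\psi=s\cdot\pi$. The set $\{\phi\geq\psi\}$ is the disjoint union of the closed set $\{\phi\geq0\}\times\{\psi\leq0\}$ and of $\{0<\psi\leq\phi\}$ and $\{\psi\leq\phi<0\}$. The last two have no cohomology with compact support, since their fibres over $X^\circ$ have none. Therefore
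$$H^*_c(\{s\cdot u\geq0\})=H_c^*(\{\phi\geq0\})\otimes H^*_c(\{\psi\leq0\}).$$
Let $s$ have smallest flat $A$. By Lemmas \ref{lem-X} and \ref{lem-W}, if this group is nonzero in degree $2n-|A|+j$ with $j\geq1$, then $s$ lies in an algebraic cone of codimension $j$ in $A_\C$. Hence, for every $q$, the $s\in S^{n-1}$ with $H^q_c(\{s\cdot u\geq0\})\neq0$ lie in a closed semialgebraic set of dimension at most $2n-1-q$.

Let $E=\{(p,s)\in U\times S^{n-1}:s\cdot u(p)<0\}$. By the Leray spectral sequence over $S^{n-1}$, the complement of $E$ has $H_c^{2n}=0$. By duality, $H_{n-1}(U\times S^{n-1},E)=0$. So $\{\mathrm{pt}\}\times S^{n-1}$ is homologous to a cycle in $E$. The projection $\gamma$ of this cycle to $U$ bounds a compact chain $N$. On $E$ the map $-u$ is homotopic to $s$ within $\R^n\setminus\{0\}$, so $u(\gamma)$ has nonzero winding number about $0$. Hence $u(N)$ contains a neighbourhood of $0$.
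\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-trop}]
Fix a generic vector $v\in\R^n$. For each cone $\sigma$, let $Z_\sigma$ be the set of limits, as $\varepsilon\to0^+$, of points $z\in X$ with $\re z\in\sigma+\varepsilon v$. It is semialgebraic, and $\re Z_\sigma\subset\sigma$. By Lemma \ref{lem-link}, some $Z_\sigma$ is Zariski dense.

Let $H\subset\C^d$ be the closure of $z_\sigma(X)$ and let $j=\dim H$. The set $z_\sigma(Z_\sigma)$ is Zariski dense in $H$, so it has real dimension at least $j$. It is contained in the limit of the fibres of $\re:H\to\R^d$ along a generic ray, and these have real dimension at most $2j-d$. Thus $j\leq2j-d$, and $j=d$.
\end{proof}

\section{Balanced boxes}

Let $\K$ be the field of Puiseux series in $1/t$, and let $\OO_\K$ be the ring of elements of degree $\leq0$. A \emph{box} is a set $E=p+t^\lambda\OO_\K^n$, written in some basis of $\Z^n$, with $p\in\K^n$ and $\lambda\in\Q^n$. The \emph{reduction} $X_\lambda$ of $X$ in $E$ is the cycle obtained by reducing $t^{-\lambda}(X-p)$ and discarding the components at infinity. It is computed by the initial part of the Chow form, so $X_{\lambda+\varepsilon\mu}=(X_\lambda)_\mu$ for small $\varepsilon>0$. We call $E$ \emph{balanced} if $X_1\times\gr_\lambda W$ is rotund for some component $X_1$ of $X_\lambda$.

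\begin{Prop}\label{prop-box}
If $X\times W$ is rotund of dimension $n$, there is a balanced box $t^\lambda\OO_\K^n$ with all $\lambda_j>0$.
\end{Prop}

For the induction we allow a decomposition of $\Z^n$ into \emph{blocks} with respect to which $W$ is a product, and we use only bases compatible with the blocks. The blocks of $\gr_\lambda W$ are obtained by splitting each block according to the weights. The span of a cone of $W$ is a product of subspaces of the blocks. By Proposition \ref{prop-trop}, we can fix a cone $\sigma$ to which $X$ is transverse.

\subsection{Boxes through a given point}

\begin{lem}\label{lem-linear}
Every smooth point $p\in X(\K)$ at which $z_\sigma$ is \'etale lies in a balanced box.
\end{lem}

\begin{proof}
Let $L=T_pX$. After replacing $t$ by a root, $L$ is defined over $\C((1/t))$, and we use integer weights. It is enough to find $\lambda$ such that the reduction $\bar L$ of $t^{-\lambda}L$ makes $\bar L\times\gr_\lambda W$ rotund, because $\bar L$ is the reduction of $X$ in $p+t^{\lambda-N}\OO_\K^n$ for large $N$.

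Let $L_S$ be the Pl\"ucker coordinates of a fixed basis of $L$, and put
$$G(\lambda)=\sum_\nu\nu\,\mathrm{codim}\,W^{(\nu)}+\max_S\Big(\deg L_S-\sum_{j\in S}\lambda_j\Big).$$
Let $F_\nu\subset\Q^n$ be spanned by the basis vectors of weight $\leq\nu$. Since $|\sigma^\perp\cap F_\nu|\geq\mathrm{codim}\,W_{F_\nu}$, the first sum is at least the total weight of a basis of $\sigma^\perp$ adapted to this filtration. So the integer $G(\lambda)$ is at least $\deg\det(z_\sigma|_L)$. Choose the basis of $\Z^n$ and $\lambda$ to minimise it.

Suppose that $\bar L\times W'$ is not rotund, where $W'=\gr_\lambda W$. Let $s$ run through a one-parameter group which scales the blocks of $W'$ with distinct exponents. No $s\bar L$ is transverse to a cone of $W'$, so no $s\bar L\times W'$ is rotund, by Proposition \ref{prop-trop}. By countability, a single subspace $A$ witnesses this for generic $s$. Replace $A$ by $\lim sA$. By semicontinuity of ranks, applied to $\bar L$ and to the spans of the cones of $W'$, we obtain a subspace $A=\bigoplus A_\nu$, compatible with the blocks of $W'$, with
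$$\dim\bar L_A<|A|-\dim W'_A.$$
Choose the basis adapted to $A$, and lower the weights on $A$ by one. The maximum in $G$ increases by at most $\dim\bar L_A$. Each $F_\nu$ becomes $F_\nu+A_{\nu+1}$, so by summation by parts the first sum decreases by $|A|-\dim W'_A$. This contradicts minimality.
\end{proof}

For a box $E=p+t^\lambda\OO_\K^n$, put $\Delta(E)=\max_j(\max(1,\deg p_j)-\lambda_j)$. If $\Delta(E)\leq0$, then $E=t^\lambda\OO_\K^n$ and all $\lambda_j\geq1$.

\begin{lem}\label{lem-min}
For $p$ as above, $\max(\Delta,0)$ attains its minimum on the balanced boxes containing $p$.
\end{lem}

\begin{proof}
Fix the basis. The cycle $X_\lambda$ depends only on which coefficients of the Chow form of $X-p$ dominate, and $\gr_\lambda W$ depends only on the order of the weights. So the balanced $\lambda$ form a union of faces of a finite rational hyperplane arrangement. A polynomial over $\K$ takes only finitely many degrees at rational points. Hence only finitely many arrangements, and finitely many vectors $(\deg p_j)$, occur as the basis varies.

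It remains to see that, for a fixed basis, the balanced $\lambda$ form a closed set. Suppose that $\lambda+\varepsilon\mu$ is balanced for small $\varepsilon>0$. Then a component of $(X_\lambda)_\mu$ is transverse to a cone $\sigma_1$ of $\gr_\mu\gr_\lambda W$. By Lemma \ref{lem-gr}, $\sigma_1^\perp$ is spanned by the $\mu$-initial parts of the elements of $\sigma_0^\perp$, for some cone $\sigma_0$ of $\gr_\lambda W$. If no component of $X_\lambda$ were transverse to $\sigma_0$, a nonzero polynomial in $z_{\sigma_0}$ would vanish on $X_\lambda$. Its initial part would be a nonzero polynomial in $z_{\sigma_1}$ vanishing on $(X_\lambda)_\mu$, which is impossible.
\end{proof}

\subsection{Proof of Proposition \ref{prop-box}}
Let $\mathcal G$ be the group generated by the translations and the scalings of the blocks. Let $\mathcal S$ be the identity component of the stabiliser of $X$ in $\mathcal G$. We use descending induction, first on the number of blocks and then on $\dim\mathcal S$.

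The statement is invariant under translating $X$. So we may assume $\mathcal S=U\rtimes H$, where $U$ is a space of translations and $H$ is a torus of block scalings. The spaces $\C^n$ and $U$, and the target $\C^d$ of $z_\sigma$, split according to the weights $\chi$ of $H$. Call $\chi$ \emph{covered} if $z_\sigma$ maps $U^\chi$ onto $(\C^d)^\chi$. For each other $\chi$, choose a nonzero linear form $\ell_\chi$ on $(\C^d)^\chi$ which vanishes on $z_\sigma(U^\chi)$. Take $p$ as in Lemma \ref{lem-linear} with $z_\sigma(p)=tv$, for a generic $v\in\C^d$.

Let $E$ be given by Lemma \ref{lem-min}, and let $X_1$ witness that it is balanced. If $\Delta(E)\leq0$ we are done, so assume $\Delta(E)>0$. If the induction hypothesis applied to $X_1\times\gr_\lambda W$, it would give weights $\mu>0$ such that $\lambda+\varepsilon\mu$ is balanced and has smaller $\Delta$. So it does not apply. In particular $\lambda$ is constant on each block, and $E=g\OO_\K^n$ with $g\in\mathcal G(\K)$.

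The Chow point of $g^{-1}X$ reduces to a point in the closure of the $\mathcal G$-orbit of $X$. If that point were outside the orbit, its stabiliser would have larger dimension than $\mathcal S$, and the identity component of this stabiliser would preserve $X_1$. The induction hypothesis would then apply. So the point lies in the orbit. By Hensel's lemma for the smooth orbit map, we can then take $g\in\mathcal S(\K)$. That is, $E=u+h\OO_\K^n$ with $u\in U(\K)$ and $h\in H(\K)$.

Since $p\in E$, applying $\ell_\chi$ gives $\deg\chi(h)\geq1$ for every $\chi$ which is not covered. Let $E'$ be the box centred at $0$ with weight $\max(1,\deg\chi(h))$ on the $\chi$-space. Then $X(\K)\cap E'$ contains $hX(\C)+(U(\K)\cap E')$, and the reduction of this set has Zariski dense image under $z_\sigma$. As the weights are constant on the blocks, $E'$ is balanced. \qed

\subsection{The window}
From here to the end of Section 6, $V$ is simple and fibrewise rotund, and $K_0\subset\C$ is a countable algebraically closed field of definition of $V$. We keep the notation $X$, $W$, $d$, $k$.

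\begin{lem}\label{lem-window}
There are a basis of $\Z^n$, integers $1\leq\lambda_1\leq\cdots\leq\lambda_n$, a point $a\in\C^n$, an injective linear map $L:\C^d\to\C^n$ and, for large $R$, holomorphic maps $z:\{|y|\leq3\}\to X$, semialgebraic in $(R,y)$, such that
\begin{equation}\label{eq-window}
z_j(y)=R^{\lambda_j}a_j+\Lambda_j\big(L_j(y)+O(R^{-1/4})\big),\qquad\Lambda_j=R^{\lambda_j-1/4}.
\end{equation}
The coordinates of $y$ are $d$ of the functions $(z_j-R^{\lambda_j}a_j)/\Lambda_j$, and the following hold.
\begin{itemize}
\item[(a)] There is a cone $\sigma$ of $\gr_\lambda W$, as in Lemma \ref{lem-gr}, whose complex span is complementary to $L(\C^d)$. The point $\re a$ lies in the relative interior of a face $\tau$ of $\sigma$. If $\re L(y)$ lies in the span of $\sigma$, then it lies in the span of $\tau$.
\item[(b)] For each nonzero $P\in K_0[X]$, we have $\log|P(z(y))|=O(\log R)$.
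\item[(c)] For $P\in\C[X]$ of bounded degree and of norm one, $\sup_{|y|\leq2}|P\circ z|\geq R^{-C}$. The quotient $h$ of $P\circ z$ by this supremum satisfies $\int_{|y|\leq3/2}|\log|h||\leq C$.
\item[(d)] The fibre of $V$ over $z(y)$ has pure dimension $k$, and its image under $\Log$ is at Hausdorff distance $O(\log R)$ from $\Sigma(W)$.
\end{itemize}
\end{lem}

\begin{proof}
Take $\lambda$ and $X_1$ from Proposition \ref{prop-box}, and apply Proposition \ref{prop-trop} to $X_1\times\gr_\lambda W$. The set $\{z\in X_1:\re z\in\sigma\}$ is semialgebraic and Zariski dense. So it contains an open piece of the totally real manifold $z_\sigma^{-1}(\ii\R^d)$, on which $z_\sigma$ is \'etale and $\re z$ stays in the relative interior of one face $\tau$. Choose $a$ in this piece, generic in $X_1$ over $K_0$, and let $L$ parametrise $T_aX_1$. This gives (a).

After multiplying $\lambda$ by an integer, the normalisation of the family $R^{-\lambda}X$ is smooth over the $1/R$-line at a point above $a$, and its special fibre is \'etale over $X_1$ there. We obtain a holomorphic parametrisation $g(1/R,v)$ of $R^{-\lambda}X$, with $g(0,v)=a+L(v)+O(|v|^2)$, in which $v$ consists of $d$ coordinates of $g-a$. Put $z(y)=R^\lambda g(1/R,R^{-1/4}y)$. This gives \eqref{eq-window}.

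A nonzero $P\in K_0[X]$ is a power of $R$ times a function which does not vanish identically on the relevant component of the special fibre. That function is nonzero at the generic point above $a$, which gives (b).

Each $P\circ z$ is a convergent Laurent series in $R^{-1/4}$ whose coefficients are polynomials in $y$. By Gaussian elimination over the field of such scalar series, the span of those of bounded degree has a basis with linearly independent leading coefficients. So the supremum is at least $R^{-C}$, and $h$ is uniformly close to a polynomial of bounded degree and of supremum one. Compactness for plurisubharmonic functions gives (c).

Over a Zariski open subset of $X$ defined over $K_0$, the family $V$ has a relative normal crossings resolution and compactification. So the Hausdorff distance in (d) is locally bounded there. For the maximum norm, its exponential is a semialgebraic function of $z$. Now (d) follows from (b) and the \L ojasiewicz inequality.
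\end{proof}

\section{Approximate solutions}

We work in an $\aleph_1$-saturated nonstandard extension, and take $R$ infinite. A number is \emph{moderate} if it is bounded by a standard power of $R$. \emph{Definable} refers to the o-minimal expansion of the real exponential field by the restricted sine \cite{DM}. Parameter sets are countable, and always contain $R$ and the real and imaginary parts of the elements of $K_0$. We put $\dcl_\C(b)=\dcl(b)[\ii]$.

For $T$ a positive rational power of $R$, put
$$\OO_T=\{x:|x|\leq e^{\varepsilon T}\text{ for all standard }\varepsilon>0\},$$
$$\m_T=\{x:|x|\leq e^{-\varepsilon T}\text{ for some standard }\varepsilon>0\}.$$
Then $\OO_T$ is a valuation ring with maximal ideal $\m_T$. We write $\bar x$ for residues, and $\equiv$ for congruence modulo $\m_T$. We use Abhyankar's inequality freely: the transcendence degree of a valued field extension is at least the residual transcendence degree plus the rational rank of the extension of value groups.

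\subsection{Derivations on the residue field}
A moderate tuple $x\in{}^*\R^q$ is \emph{$T$-generic} over $b$ if its distance to every $b$-definable set of dimension $<q$ lies outside $\m_T$. Partial differentiation of definable functions then gives derivations $\partial_1,\ldots,\partial_q$ of $\dcl(b,x)$.

\begin{lem}\label{lem-der}
Let $x$ be $T$-generic over $b$.
\begin{itemize}
\item[(i)] The $\partial_s$ preserve $\OO_T$ and $\m_T$, so they act on the residue field of $\dcl_\C(b,x)$.
\item[(ii)] If $g\in\dcl(b,x)$ and all $\partial_sg\in\m_T$, then $g$ is congruent to an element of $\dcl(b)$.
\item[(iii)] If $y$ is a moderate real number and $(x,y)$ is not $T$-generic over $b$, then $y$ is congruent to an element of $\dcl(b,x)$.
\end{itemize}
\end{lem}

\begin{proof}
A $b$-definable set containing $x$ contains a ball about $x$ of radius outside $\m_T$. Let $r$ and $\varepsilon>0$ be rational. By the mean value theorem, $|g|\leq e^{rT}$ and $|\partial_sg|>e^{(r+\varepsilon)T}$ cannot both hold on such a ball. This gives (i).

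For (ii), consider the points of a moderate cube where $|\nabla g|\leq e^{-\varepsilon T}$. Their image under $g$ is a finite union of intervals with endpoints in $\dcl(b)$. A definable section of $g$ over these intervals is a curve of moderate length, so their total length lies in $\m_T$.

For (iii), $(x,y)\equiv(x',y')$ for a point of a $b$-definable set of dimension $\leq q$. As $x'$ is $T$-generic, $y'=G(x')$ with $G$ definable over $b$. By the proof of (i), $G(x)\equiv G(x')$.
\end{proof}

\begin{lem}\label{lem-large}
Let $\mathcal D$ be a $b$-definable subset of a moderate cube, of dimension $\leq q$. Let $\mathcal D'\subset\mathcal D$ be internal, and suppose that its projection to some $q$ coordinates has measure outside $\m_T$. Then $\mathcal D'$ contains a point $p$ whose projection $x$ is $T$-generic over $b$, with $p\in\dcl(b,x)$.
\end{lem}

\begin{proof}
Choose $T'=o(T)$ much larger than $\log R$ and than minus the logarithm of the measure. In a moderate cube, the $e^{-T'}$-neighbourhood of a definable set of dimension $<q$ has measure at most $R^Ce^{-T'}$. By saturation we can choose $x$ outside all these neighbourhoods. The fibre of $\mathcal D$ over $x$ is then finite.
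\end{proof}

\subsection{Counting}

\begin{fact}\label{fact-PW}
Given $\varepsilon>0$ and a definable family of subsets of $\R^l$ of dimension $<l$, there is $C$ with the following property. For $Q\geq2$, the integer points of norm $\leq Q$ within distance $Q^{-C}$ of a member of the family lie on at most $CQ^\varepsilon$ algebraic hypersurfaces of degree $\leq C$.
\end{fact}

For points on the member itself, this is the main lemma of \cite{PW}, after dividing by $Q$. Its proof shows that certain integer determinants have absolute value less than $1/2$, and they remain less than $1$ under a perturbation of size $Q^{-C}$. See also \cite{Hab}.

\begin{Prop}\label{prop-few}
Let $Q$ be infinite and moderate, and let $\varepsilon>0$ be standard. There is a countable union $Z_Q$ of internal subsets of ${}^*\C^l$, each of cardinality $\leq Q^\varepsilon$, with the following property. Let $z,u\in{}^*\C^l$ be moderate, with $|\im u_j|\leq\pi$, such that the coordinates of $w=e^u$ are units of $\OO_T$. Suppose that $z\equiv u+2\pi\ii m$ for an integer vector $m$ with $|m|\leq Q$, and that
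\begin{equation}\label{eq-min}
\td\big(\bar z,\bar w/K_0(\bar z_B,\bar w_B)\big)<l-|B|\qquad\text{for every proper subspace }B\subset\Q^l.
\end{equation}
Then $u$ is congruent to a point of $Z_Q$.
\end{Prop}

\begin{proof}
Start with the empty tuple $b$. At most $l$ times, append to $b$ the coefficients of one of the hypersurfaces which Fact \ref{fact-PW}, with exponent $\varepsilon/2l$, gives for a $b$-definable set. The resulting tuples form a countable union of internal sets of cardinality $\leq Q^\varepsilon$. Let $Z_Q$ be the union of the sets $\dcl_\C(b)^l$.

Let $x$ be a subtuple of $m$ which is a transcendence basis of $m$ over $\dcl(b)$. If $x$ is not $T$-generic over $b$, it lies on one of the hypersurfaces, and appending its coefficients lowers the transcendence degree. So we can choose $b$ for which $x$ is $T$-generic. Extend $x$ by real coordinates of $u$ to a maximal $T$-generic tuple $x'$. By Lemma \ref{lem-der}(iii), we may assume that $u\in\dcl_\C(b,x')$ and $z=u+2\pi\ii m$.

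Let $\mathcal C$ be the field of constants of the induced derivations on the residue field, and let $B=\{\mu\in\Q^l:\mu\cdot\bar u\in\mathcal C\}$. Write $r$ for the length of $x$. Fact \ref{fact-Ax} gives $\td(\bar u,\bar w,\bar m/\mathcal C)\geq l-|B|+r$, while $\td(\bar m/\mathcal C)\leq r$. So
$$\td(\bar z,\bar w/\mathcal C(\bar m))\geq l-|B|.$$
The field $\mathcal C(\bar m)$ contains $K_0$, $\bar z_B$ and $\bar w_B$. By \eqref{eq-min}, $B=\Q^l$. We conclude by Lemma \ref{lem-der}(ii).
\end{proof}

\subsection{Thin families}
Put $f_j=e^{z_j(y)}/w_j$ and
$$Y_0=\{(y,w):|y|<2,\ (z(y),w)\in V\}.$$
We regard $\Q^j$ as the span of the first $j$ basis vectors.

\begin{defn}
Let $T=\Lambda_j$. A \emph{near-solution of level $j$} is a point of $Y_0$, with $\Log w$ moderate, at which $f_1\equiv\cdots\equiv f_j\equiv1$. It is \emph{deficient} if there is $A\subset\Q^j$ such that $w_A$ consists of units and $\td(\bar z_A,\bar w_A/K_0)<|A|$.

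A \emph{pencil} is a set of polynomials $P-c$, where $P$ is fixed and $c$ runs through a $1/R$-separated set of moderate constants. We require that $P$ has finite coefficients and that its standard part is nonconstant on $X$. A \emph{thin family of level $j$} is an internal union of at most $R^{1/4}$ pencils, with a standard bound on the degrees, which has $o(\Lambda_j)$ members in all.
\end{defn}

\begin{Prop}\label{prop-thin}
There are countably many thin families of level $j$ such that, at every deficient near-solution of level $j$, some member of one of them takes a value in $\m_{\Lambda_j}$.
\end{Prop}

\begin{proof}
Write $\Lambda=\Lambda_j$, and let $A$ be minimal witnessing deficiency. Then \eqref{eq-min} holds for $(z_A,w_A)$. We have $z_A\equiv\log w_A+2\pi\ii m$ with $|m|\leq R^C$. By Proposition \ref{prop-few},
\begin{equation}\label{eq-zeta}
z_A\equiv\zeta+2\pi\ii m,\qquad w_A\equiv e^\zeta,
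\end{equation}
where $\zeta$ lies in one of countably many internal sets of cardinality $\leq R^{1/16n}$. We attach one pencil to each $\zeta$. By Lemma \ref{lem-window}(b), $\bar z_A$ is generic in $X_A$ over $K_0$, so $\dim X_A<|A|$.

\emph{Case 1: $\bar z_A$ is not generic over $K_0(\bar w_A)$.} There is a polynomial $P_0$ over $K_0$ such that $P_0(\cdot,\bar w_A)$ vanishes at $\bar z_A$ but not on $X_A$. Expand $P_0(\cdot,e^\zeta)$ in a fixed basis of $\C[X]$ containing $1$. Its largest nonconstant coefficient is a unit. Dividing by it gives one polynomial $P-c$ for each $\zeta$. There are countably many choices of $P_0$.

In the remaining cases, $\bar z_A$ and $\bar w_A$ are independent over $K_0$.

\emph{Case 2: $X_A$ is not a translate of the complexification of a real subspace.} By \eqref{eq-window}, $z_A(y)$ is a constant plus $\Lambda(L'(y)+O(R^{-1/4}))$, for a standard linear map $L'$ of rank at most $\dim X_A$. Let $N$ be the space of real vectors in the image of $L'$. There is a real linear form $\nu$ which vanishes on $N$ and is nonconstant on $X_A$. Otherwise $X_A$ would lie in a translate of $N_\C$, and would equal it by dimension.

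By Dirichlet's theorem, there are an integer $1\leq q\leq R^{1/8}$ and an integer vector $\mu$ with $\mu-q\nu=O(R^{-1/8n})$. Consider the points $y$ with $|\re z_A(y)-\re\zeta|\leq1$. The difference of two values of $z_A$ at such points has size $O(\Lambda)$, and lies within $O(\Lambda R^{-1/4})$ of $\ii N$. So $\mu\cdot z_A$ varies by $O(\Lambda R^{-1/8n})$ on them. By \eqref{eq-zeta}, $\mu\cdot z_A$ is congruent to an element of $\mu\cdot\zeta+2\pi\ii\,{}^*\Z$. Take $P=\mu\cdot z_A/q$. Each pencil has $O(\Lambda R^{-1/8n})$ members, and the family is thin.

\emph{Case 3: $X_A$ is a translate of $N_\C$, with $N$ a real subspace.} By freeness, $N\neq0$ and $N$ is not rational. Let $\Pi$ be the group of moderate integer vectors whose distance to $N$ lies in $\m_\Lambda$. Its span has dimension at most $\dim N$, because a nonzero integer minor is not in $\m_\Lambda$. For each $\zeta$, choose an integer vector $m(\zeta)$ of norm $\leq R^C$ for which $\zeta+2\pi\ii m(\zeta)$ is closest to $X_A$. In \eqref{eq-zeta} we then have $m\in m(\zeta)+\Pi$.

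If the span of $\Pi$ has dimension less than $\dim N$, take a unit vector $v\in{}^*N$ orthogonal to it, and $P=v\cdot z_A$. One constant $c$ for each $\zeta$ suffices.

Otherwise $\Pi$ is the set of moderate points of a lattice of rank $\dim N$. Let $H$ be its last successive minimum. It is infinite, since $N$ is not rational. As $m$ is within $O(1)$ of $N$, there is $m'\in\Pi$ with $|m-m'|=O(H)$. Subtract from $z_A$ the vector $2\pi\ii$ times the projection of $m'$ to $N$. The new point lies in $X_A$. It still satisfies \eqref{eq-min}, because the original $\bar z_A$ was generic over $K_0(\bar w_A)$ and all fibres of the linear maps $X_A\to X_B$ have the same dimension. So Proposition \ref{prop-few}, with $Q=O(H)$, lets us take $\zeta$ in internal sets of cardinality $\leq\min(H^{1/2},R^{1/4})$.

Choose a unit vector $v\in{}^*N$ orthogonal to all but the last vector of a reduced basis of the lattice. Then $v\cdot\Pi\subset H'\,{}^*\Z$ with $H'$ comparable to $H$. With $P=v\cdot z_A$, each $\zeta$ needs $O(1+\Lambda/H)$ constants. The total is $O(R^{1/4}+\Lambda H^{-1/2})=o(\Lambda)$.
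\end{proof}

\section{The theorem about exponential points}

\begin{theorem}[Theorem \ref{introB}]\label{thmB}
If $V$ is simple and fibrewise rotund, its exponential points are Zariski dense.
\end{theorem}

We use standard facts on positive currents \cite[Chapter III]{Dem}, with $dd^c\log|f|=[f=0]$. In this section $\varepsilon>0$ is a small standard number, $C$ denotes standard constants independent of $\varepsilon$, and $o(1)$ denotes infinitesimals. Lengths and gradients refer to the metric $|dy|^2+|dw/w|^2$. Put
$$\xi_j=\frac{\log|w_j|-R^{\lambda_j}\re a_j}{\Lambda_j},\qquad\Psi_0=|y|^2+|\xi|^2,$$
$$\beta_y=dd^c|y|^2,\qquad\beta_j=dd^c\xi_j^2,\qquad\beta=dd^c\Psi_0.$$
Let $M=\prod_\nu R^{-(\nu-1/4)\dim W^{(\nu)}}$, and let $\chi(t)=\max(1-t,0)^3/3$.

\subsection{The mass of the blurred solutions}

\begin{lem}\label{lem-mass}
On $Y_0\cap\{\Psi_0<2\}$, the measure $\beta^n$ is the sum of a measure whose projection to the $y$-space has density $O(M)$ and a measure of mass $O(MR^{-3/4})$. Suppose that $i=0$ or $\lambda_i<\lambda_{i+1}$, and put
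$$\beta'=\sum_{l>i}\beta_l,\qquad k'=k-\dim W_{\Q^i}.$$
Then $\beta'^{\,k'+1}\wedge\beta^{n-k'-1}$ has mass $O(MR^{-3/4})$.
\end{lem}

\begin{proof}
Expand $\beta^n$ into terms $\beta_y^{n-|S|}\wedge\bigwedge_{j\in S}\beta_j$. Coordinate projections of $V$ have bounded degree, and $\beta_j$ has mass $O(1/\Lambda_j)$ on the annulus $|\xi_j|<2$. So such a term has mass $O(\prod_{j\in S}\Lambda_j^{-1})$. If $|S|=k$, its projection to the $y$-space has density bounded in the same way.

The term vanishes unless $w_S$ contains a transcendence basis of $W$. For such $S$ the product is at most $M$. It is at most $MR^{-3/4}$ unless $S$ has exactly $\dim W^{(\nu)}$ elements of each weight $\nu$.
\end{proof}

\begin{lem}\label{lem-lower}
There is a standard $\kappa>0$ such that, for every small $\varepsilon$, there are standard smooth convex functions $\gamma_j$, within $\varepsilon$ of $\max(t,0)$, for which $v_j=\gamma_j(\log|f_j|/\Lambda_j)$ and $\alpha_j=dd^cv_j$ satisfy
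$$\int_{Y_0}\chi(\Psi_0)\,\alpha_1\wedge\cdots\wedge\alpha_n\geq\kappa M.$$
On $\{\Psi_0<2\}$ we have $|v_j|\leq C$ and $\alpha_j\leq C_\varepsilon\beta$, with $C_\varepsilon$ standard.
\end{lem}

\begin{proof}
By \eqref{eq-window}, $\log|f_j|/\Lambda_j=\re L_j(y)-\xi_j+o(1)$, also after differentiation. This gives the last assertion.

Fix $s$ in the relative interior of $\sigma$ with $|s|\leq1/2$. Let $\gamma_j''$ be a bump function of integral one, supported within $\varepsilon'$ of $-\varepsilon s_j$, where $\varepsilon'$ is much smaller than $\varepsilon$. Let $\mathcal P$ be the real $d$-dimensional space of those $y$ for which $\re L(y)$ lies in the span of $\sigma$. By Lemma \ref{lem-window}(a), for $y\in\mathcal P$ the point $\re L(y)+\varepsilon s$ lies in the relatively open cone
$$\sigma^+=\mathrm{span}(\tau)+\mathrm{relint}(\sigma).$$
Choose a set $S$ of $k$ coordinates independent on $\sigma$, and let $\ell:\R^S\to\mathrm{span}(\sigma)$ invert the projection. Since $\sigma$ is a cone of $\gr_\lambda W$, we have $\prod_{j\in S}\Lambda_j^{-1}=M$.

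Let $G$ be a standard relatively compact open subset of $\ell^{-1}(\sigma^+)$, and let $\tilde\sigma$ be as in Lemma \ref{lem-gr}. By the rate of convergence in that lemma, the points of $\mathrm{span}(\tilde\sigma)$ with $\xi_S\in G$ satisfy $\xi=\ell(\xi_S)+o(1)$. They lie in $\tilde\sigma$, at distance at least a standard multiple of $\Lambda_1$ from its boundary, and hence from the other cones of the fan. Let $Y^\sigma$ be the part of $Y_0$ where $\xi_S\in G$ and $\Log w$ is within $\Lambda_1^{1/2}$ of $\mathrm{span}(\tilde\sigma)$. By Lemma \ref{lem-window}(d), $Y^\sigma$ is nonempty and proper over $\{(y,w_S):\xi_S\in G\}$. So it is a finite branched cover of this domain.

Choose $G$ and a standard smooth function $\chi_1(y,\xi_S)\geq0$, compactly supported in $\{\xi_S\in G\}$, such that $\chi_1\leq\chi(\Psi_0)$ on $Y^\sigma$. We can arrange that $\chi_1\geq1/100$ at the points where $y\in\mathcal P$, $|y|\leq r$ and $\ell(\xi_S)=\re L(y)+\varepsilon s$, with $r>0$ independent of $\varepsilon$. It suffices to bound $\int_{Y^\sigma}\chi_1\bigwedge\alpha_j$ from below.

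On $Y^\sigma$, replace $v_j$ by $\gamma_j(\re L_j(y)-\ell_j(\xi_S))$, one $j$ at a time. By integration by parts and Lemma \ref{lem-mass}, this changes the integral by $o(M)$. The complex linear map $(y,\zeta)\mapsto L(y)-\ell(\zeta)$ is invertible. So, after integrating over the arguments of $w_S$, the new integral is at least a constant independent of $\varepsilon$ times
$$M\int\chi_1(y,\xi_S)\prod_j\gamma_j''\big(\re L_j(y)-\ell_j(\xi_S)\big)\,dy\,d\xi_S.$$
As $\varepsilon'\to0$, the last integral tends to a fixed multiple of the integral of $\chi_1$ over $y\in\mathcal P$, with $\ell(\xi_S)=\re L(y)+\varepsilon s$. This is bounded below independently of $\varepsilon$.
\end{proof}

\subsection{Removing the blurring from one equation}
We need the following form of the Chern--Levine--Nirenberg inequality.

\begin{lem}\label{lem-CLN}
Let $\Psi$ be a smooth plurisubharmonic function with $\{\Psi\leq r'\}$ compact. Let $\Theta$ be a closed positive current of bidimension $(1,1)$ near this set. Let $g\leq0$ and $v$ be continuous plurisubharmonic functions with $|v|\leq1$. For $r<r'$,
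$$\int_{\Psi\leq r}|g|\,\Theta\wedge dd^cv\leq\frac4{r'-r}\int_{\Psi\leq r'}|g|\,\Theta\wedge dd^c\Psi.$$
\end{lem}

\begin{proof}
Put $\psi=4(\Psi-r)/(r'-r)-2$ and $\tilde v=\max(v,\psi)$. Then $\tilde v=v$ near $\{\Psi\leq r\}$, and $\tilde v-\psi\geq0$ has compact support in $\{\Psi<r'\}$. Now use $\int g\,\Theta\wedge dd^c(\tilde v-\psi)=\int(\tilde v-\psi)\,\Theta\wedge dd^cg\geq0$.
\end{proof}

Define analytic cycles $Y_j$ of dimension $n-j$ inductively. Discard the components of $Y_{j-1}$ on which $f_j$ is identically $1$, and let $Y_j$ be the divisor of $f_j-1$ on the rest. Put
$$S_j=[Y_j]/(M\Lambda_1\cdots\Lambda_j).$$
Where all the $\im z_l$ and $\arg w_l$ lie in given intervals of length one, the $f_l$ are definable with parameters, and hence so is the support of $Y_j$. A moderate number of such regions cover $\{\Psi_0\leq2\}$. We call the resulting sets the \emph{pieces} of $Y_j$, and view them in the real coordinates of $(y,\log w)$.

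\begin{defn}
A \emph{cutoff of level $j$} is an internal finite sum $\rho_j=-\sum_lT_l^{-1}\log|H_l(y)|$ which is not finite at any deficient near-solution of level $j$. Here the $H_l$ are nonzero holomorphic functions on $|y|<2$ with $|H_l|\leq1$, and $T_l\geq1$ and $\sum T_l=o(\Lambda_j)$.
\end{defn}

Given cutoffs $\rho_1,\ldots,\rho_j$, put $\Psi_j=\Psi_0+\rho_1+\cdots+\rho_j$. For $r\leq2$ the set $\{\Psi_j\leq r\}$ is compact. Near it, $\Psi_j$ is smooth and $dd^c\Psi_j=\beta$. By the Cauchy estimates, the gradient of $\Psi_j$ on it lies in $\OO_{\Lambda_j}$. Finally put
$$v'_j=\Lambda_j^{-1}\max(\log|f_j-1|,-\varepsilon\Lambda_j).$$
This function is plurisubharmonic, and $|v_j'-v_j|\leq2\varepsilon+o(1)$.

\begin{Prop}\label{prop-step}
Let $\rho_1,\ldots,\rho_j$ be cutoffs, and let $r<r'<2$ be standard. There is a standard $c>0$ such that the following hold.
\begin{itemize}
\item[(i)] For every Lipschitz form $\omega$ supported in $\{\Psi_j\leq r\}$,
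$$\Big|\int(S_j-S_{j-1}\wedge dd^cv_j')\wedge\omega\Big|\leq e^{-c\Lambda_j}\|d\omega\|_\infty.$$
\item[(ii)] Let $g(y)\leq0$ be plurisubharmonic, with supremum norm and Lipschitz constant in $\OO_{\Lambda_j}$ on $|y|\leq3/2$. Let $\Gamma$ be a product of $n-j$ forms, each equal to $\beta$ or to a sum of some $\beta_l$. Then
$$\int_{\Psi_j\leq r}|g|\,S_j\wedge\Gamma\leq C\int_{\Psi_{j-1}\leq r'}|g|\,S_{j-1}\wedge\Gamma\wedge\beta+e^{-c\Lambda_j}.$$
\item[(iii)] On $\{\Psi_j\leq r\}$, the mass of $S_j\wedge\beta^{n-j}$ is at most $C$, and the multiplicities of $Y_j$ lie in $\OO_{\Lambda_j}$.
\end{itemize}
\end{Prop}

\begin{proof}
We use induction on $j$. For $j=0$, the mass bound is Lemma \ref{lem-mass} and the multiplicities are one.

(i) Put $T=\Lambda_j$. Up to normalisation, $S_{j-1}\wedge dd^cv'_j$ is the average over $\phi$ of the divisors of $f_j-1-e^{-\varepsilon T+\ii\phi}$ on $Y_{j-1}$. The discarded components contribute nothing. Each such divisor differs from $Y_j$ by the boundary of the real chain $\mathcal D_\phi$ cut out, on the other components, by
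$$f_j\in1+[0,e^{-\varepsilon T}]e^{\ii\phi}.$$
This chain has dimension $q=2(n-j)+1$. By Stokes' theorem and the bound on the multiplicities, it suffices to show that the volume of $\mathcal D_\phi\cap\{\Psi_j\leq r\}$ lies in $\m_T$ for every $\phi$.

Suppose not. Coordinate projections of a piece have generic fibres of bounded cardinality. So Lemma \ref{lem-large} applies to some piece and some $q$ real coordinates. It gives a point $(y,w)$ and $q$ derivations. The point is a near-solution of level $j$ at which $\rho_j$ is finite, so it is not deficient. Consider the residues of the $q$ vectors $(\partial_sz,\partial_s\log w)$. They determine the residues of the $\partial_sy$, and $q$ of the real coordinates of the vectors $(\partial_sy,\partial_s\log w)$ form the identity matrix. So over the complex residue field they span a space of dimension at least $n-j+1$. By Lemma \ref{lem-der}(i), they are annihilated by $\theta_1,\ldots,\theta_j$.

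Let $A$ be spanned by the $m\in\Z^n$ for which $w^m$ is a unit, and let $F=K_0(\bar z,\bar w_A)$. Abhyankar's inequality gives $\td(F/K_0)\leq|A|$. Our vectors lie in the space $\mathcal T$ of pairs $(v,v')$ such that $(v,v'_A)$ is the value on $(\bar z,\log\bar w_A)$ of a $K_0$-derivation from $F$ to the residue field. We have
$$\dim\mathcal T\leq\td(F/K_0)+n-|A|\leq n.$$
The forms $\theta_1,\ldots,\theta_j$ are independent on $\mathcal T$. Indeed, $v'$ is unconstrained modulo $A$, so the coefficient vector of a relation lies in the span of $A\cap\Q^j$. Lemma \ref{lem-forms}, applied to $A\cap\Q^j$, shows that it is zero. Hence our vectors span a space of dimension at most $n-j$, a contradiction.

(ii) Apply (i), with a slightly larger $r$, to $|g|\Gamma$ times a smooth cutoff function of $\Psi_j$. Then apply Lemma \ref{lem-CLN} to $\Theta=S_{j-1}\wedge\Gamma$ and a multiple of $v_j'$.

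(iii) The mass bound is (ii) with $g=-1$. Every point of $\{\Psi_j\leq r\}$ is the centre of a ball contained in $\{\Psi_j\leq r'\}$ whose radius lies outside $\m_{\Lambda_j}$. Lelong's lower bound for the volume of an analytic set in a ball then bounds the multiplicities.
\end{proof}

\subsection{Choosing the cutoffs}
This is the only place where the strict inequalities in the definition of a simple variety are used.

\begin{Prop}\label{prop-cut}
Given cutoffs $\rho_1,\ldots,\rho_{j-1}$, there is a cutoff $\rho_j$ such that
\begin{equation}\label{eq-cut}
\int_{\Psi_{j-1}\leq1}\min(\rho_j,1)\,S_{j-1}\wedge\beta^{n-j+1}=o(1).
\end{equation}
\end{Prop}

\begin{proof}
Fix a thin family of level $j$, with $D$ members. Normalise each member as in Lemma \ref{lem-window}(c), obtaining functions $h$. Let $i$ be the number of indices of weight less than $\lambda_j$, and put $\lambda_0=0$. Since $\Lambda_j\geq R^{\lambda_i+3/4}$, we can choose $T$ with
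$$D+R^{\lambda_i+1/2}=o(T),\qquad T=o(\Lambda_j).$$
Put $\rho=-T^{-1}\sum_h\log|h|$. It is not finite wherever a member of the family takes a value in $\m_{\Lambda_j}$.

It is enough to prove \eqref{eq-cut} for $\rho$. Indeed, Proposition \ref{prop-thin} then gives countably many functions $\rho^{(l)}$, which we extend to an internal sequence. By overspill there is an infinite $l_0$ such that, for all $l\leq l_0$, the function $\rho^{(l)}$ has the required form, and both $T_l/\Lambda_j$ and its integral in \eqref{eq-cut} are at most $2^{-l}/l_0$. We take $\rho_j=\sum_{l\leq l_0}\rho^{(l)}$.

The function $-\min(\rho,1)$ is plurisubharmonic, with Lipschitz constant in $\OO_{\Lambda_j}$. We have $\Lambda_{i+1}=\cdots=\Lambda_j$. So by Proposition \ref{prop-step}(ii) it suffices to show that $\min(\rho,1)$ has infinitesimal integral for the measure $\mu=S_i\wedge\beta^{n-i}$ on $\{\Psi_i\leq3/2\}$.

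Put $g_h=\max(\log|h|,-(\log R)^2)$. Applying Proposition \ref{prop-step}(ii) $i$ times, and then Lemmas \ref{lem-mass} and \ref{lem-window}(c), gives $\int|g_h|\,d\mu\leq C$. At any point, at most one member of each pencil has $\log|h|<g_h$, because the constants are $1/R$-separated. Put $T'=R^{\lambda_i+1/4}$, and let $\mathcal E$ be the set where $|h|\leq e^{-T'}$ for some $h$. Outside $\mathcal E$ we have
$$T\rho\leq\sum_h|g_h|+R^{1/4}T'.$$
By the choice of $T$, it remains to show that $\mu(\mathcal E)=o(1)$.

Let $\beta'$ and $k'$ be as in Lemma \ref{lem-mass}, and put $e=n-i-k'$. The projection $V'$ of $V$ to the coordinates $(z,w_1,\ldots,w_i)$ has dimension $i+e$, and $e\geq1$ since $V$ is simple. On $Y_i$ we have $\log|w_l|=\re z_l$ for $l\leq i$, so $\beta\leq C\beta_y+\beta'$. Hence on $Y_i$
$$\beta^{n-i}\leq C\big(\beta_y^e\wedge\beta^{k'}+\beta'^{\,k'+1}\wedge\beta^{e-1}\big).$$
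The second term contributes $o(1)$, by Proposition \ref{prop-step}(ii) and Lemma \ref{lem-mass}. We claim that, for each $h$, the contribution of the first term on $\{|h|\leq e^{-T'}\}$ lies in $\m_{T'}$. This will finish the proof.

Suppose not, and let $P-c$ be the corresponding member. Apply Lemma \ref{lem-large}, at the scale $T'$, to a piece of $Y_i$ and to $n-i$ complex coordinates of which at least $e$ belong to $y$. Include $c$ and the coefficients of $P$ among the parameters. We get a point with $P(z)\equiv c$, and derivations of the residue field whose rank on $\bar z$ is at least $e$. The coordinates $w_1,\ldots,w_i$ are units of $\OO_{T'}$, and $\partial\bar w_l=\bar w_l\partial\bar z_l$ for $l\leq i$. Let $\mathcal C$ be the constants, and let $A=\{m\in\Q^i:m\cdot\bar z\in\mathcal C\}$. Fact \ref{fact-Ax} gives
\begin{equation}\label{eq-td1}
\td(\bar z,\bar w_1,\ldots,\bar w_i/\mathcal C)\geq i-|A|+e.
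\end{equation}
If $i>0$, the point is a near-solution of level $i$ which is not deficient. The ring $\OO_{\Lambda_i}$ induces a valuation on the residue field of $\OO_{T'}$, and Abhyankar's inequality for this valuation gives
\begin{equation}\label{eq-td2}
\td(\bar z_A,\bar w_A/K_0)\geq|A|.
\end{equation}
For $i=0$ this is trivial.

Since $\bar z_A,\bar w_A\in\mathcal C$ and $\dim V'=i+e$, both \eqref{eq-td1} and \eqref{eq-td2} are equalities, and $(\bar z,\bar w_1,\ldots,\bar w_i)$ is generic in $V'$ over $K_0$. Hence $\dim V_A=|A|$, and $A=0$ by simplicity. Now \eqref{eq-td1} says that $\bar z$ is generic in $X$ over $\mathcal C$. But $\bar P(\bar z)=\bar c$, where $\bar P$ has coefficients in $\mathcal C$ and is nonconstant on $X$. This contradiction proves the claim.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}
Choose $\rho_1,\ldots,\rho_n$ by Proposition \ref{prop-cut}, and put
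$$I_j=\int\chi(\Psi_j)\,S_j\wedge\alpha_{j+1}\wedge\cdots\wedge\alpha_n.$$
By Lemma \ref{lem-lower}, $I_0\geq\kappa$. We pass from $I_{j-1}$ to $I_j$ in three steps.

First replace $\chi(\Psi_{j-1})$ by $\chi(\Psi_j)$. The difference is at most $\min(\rho_j,1)$, and $\alpha_l\leq C_\varepsilon\beta$. By \eqref{eq-cut}, the integral changes by $o(1)$.

Next replace $\alpha_j$ by $dd^cv'_j$. After integration by parts, the change is
$$\int(v_j'-v_j)\,dd^c\chi(\Psi_j)\wedge S_{j-1}\wedge\alpha_{j+1}\wedge\cdots\wedge\alpha_n.$$
Here $dd^c\chi(\Psi_j)=dd^c(\chi(\Psi_j)+\Psi_j)-\beta$, and $\chi(\Psi_j)+\Psi_j$ is plurisubharmonic. Apply Lemma \ref{lem-CLN} repeatedly, and then Proposition \ref{prop-step}(iii). Only the supremum norms of the $v_l$ enter, so the change is at most $C\varepsilon$ with $C$ independent of $\varepsilon$.

Finally replace $S_{j-1}\wedge dd^cv'_j$ by $S_j$. By Proposition \ref{prop-step}(i), the change is $o(1)$.

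Thus $I_n\geq\kappa-C\varepsilon-o(1)$, which is positive for small $\varepsilon$. So $Y_n$ has a point with $\Psi_n\leq1$. This is an exponential point $(z,w)$ of ${}^*V$ which is not deficient at level $n$. By Abhyankar's inequality $\td(z,w/K_0)\geq n$, so it lies on no proper subvariety of $V$ defined over $K_0$. Any given proper closed subset of $V$ can be assumed to be defined over $K_0$. By transfer, $V$ has a standard exponential point outside it. \qed

\section{Applications}

\subsection{Quasiminimality}
We need three known results.

\begin{fact}[\cite{Ax,Z05,K10}]\label{fact-ecl}
Every countable subset of $\C$ lies in a countable algebraically closed subfield $K$, closed under exponentials and all logarithms, such that $\td(a,e^a/K)\geq\mathrm{ldim}_\Q(a/K)+1$ for every tuple $a$ not contained in $K$.
\end{fact}

\begin{fact}[{\cite[Theorem 2.3]{BZ}}]\label{fact-Kummer}
Let $K$ be algebraically closed, and let $(x,y)$ be multiplicatively independent over $K^\times$. Fix a division system $(x^{1/m})_m$. There is $N$ such that the field type of a division system $(y^{1/m})_m$ over $K(x^\Q)$ is determined by $y^{1/N}$.
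\end{fact}

For an irreducible subvariety $S$ of $\Gm^n$, let $B(S)$ be the span of the $m\in\Z^n$ such that $w^m$ is constant on $S$.

\begin{fact}[weak Zilber--Pink, \cite{Poi,BMZ,K09}]\label{fact-ZP}
For $W\subset\Gm^n$ there is a finite set $\mathcal B$ of subspaces of $\Q^n$ with the following property. Every irreducible $S\subset W$ lies in an irreducible $S_0\subset W$ with $B(S_0)\in\mathcal B$ and
$$\dim S+|B(S)|\leq\dim S_0+|B(S_0)|.$$
\end{fact}

\begin{theorem}[Theorem \ref{introA}]\label{thmA}
The structure $(\C,+,\times)\xrightarrow{\exp}(\C,+,\times)$ is quasiminimal.
\end{theorem}

\begin{proof}
Let $K$ be as in Fact \ref{fact-ecl} and contain the parameters of a given formula. For $\Q$-subspaces $K\subset A\subset\C$ of finite dimension over $K$, put
$$\delta(A)=\td(A/K)+\td(e^A/K)-\mathrm{ldim}_\Q(A/K).$$
This function is submodular, and $\delta(A)\geq1$ for $A\neq K$. Call $A$ \emph{strong} if $\delta(A_1)\geq\delta(A)$ for all $A_1\supset A$. Every $A$ lies in a strong subspace. For $a\notin K$, the subspace $K+\Q a$ has $\delta=1$ and is strong.

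An \emph{isomorphism} $\phi:A\to A'$ is a linear bijection fixing $K$ such that $\phi$ and $e^a\mapsto e^{\phi(a)}$ extend to field isomorphisms $K(A)\to K(A')$ and $K(e^A)\to K(e^{A'})$. For $a,a'\notin K$ there is an isomorphism sending $a$ to $a'$. We show that the isomorphisms between strong subspaces have the back-and-forth property. It then follows that all elements outside $K$ of a given sort have the same type over $K$, which proves the theorem.

It is enough to extend $\phi:A\to A'$ to a strong $A_1\supsetneq A$ with no strong subspace strictly in between.

\emph{Case 1: $\delta(A_1)>\delta(A)$.} By minimality, every subspace strictly containing $A$ inside $A_1$ has $\delta>\delta(A)$. For $b\in A_1\setminus A$, submodularity then shows that $A+\Q b$ is strong. So $A_1=A+\Q b$, and $b$, $e^b$ are transcendental over $K(A)$, $K(e^A)$ respectively. Take $K'\supset A'$ as in Fact \ref{fact-ecl}, and send $b$ to any $b'\notin K'$. If $A_2\supset A'+\Q b'$, then
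$$\delta(A_2)\geq\delta(A_2\cap K')+1\geq\delta(A')+1.$$
So $A'+\Q b'$ is strong.

\emph{Case 2: $\delta(A_1)=\delta(A)$.} Let $b=(b_1,\ldots,b_n)$ be a basis of $A_1$ over $A$, divided by an integer so that Fact \ref{fact-Kummer} holds for $e^b$ with $N=1$. Take the locus of $b$ over $K(A)^{alg}$ and the locus of $e^b$ over $K(e^A)^{alg}$. Transport them by extensions of the two field isomorphisms, obtaining $X$ and $W$.

It suffices to find $b'\in X$ with $e^{b'}\in W$ which is linearly independent over $A'$. Indeed, $\dim X+\dim W=n$ and $A'$ is strong, so $b'$ and $e^{b'}$ are then generic in $X$ and $W$. By Fact \ref{fact-Kummer}, $b\mapsto b'$ extends $\phi$. Its image has the same $\delta$ as $A'$, so it is strong.

If $n=1$, one of $X$, $W$ is a point, and we take for $b'$ this point or a logarithm of it. It is not in $A'$, because $b\notin A$. Suppose $n\geq2$. By the minimality of $A_1$, the variety $X\times W$ is simple. So its exponential points are Zariski dense, by Theorem \ref{thmB}.

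Let $a$ be a basis of $A$ over $K$, of length $r$, and let $a'=\phi(a)$. Let $\tilde X$ and $\tilde W$ be the loci of $(a,b)$ and of $(e^a,e^b)$ over $K$. Let $\mathcal B$ be given by Fact \ref{fact-ZP} for $\tilde W$. Choose an exponential point $(b',e^{b'})$ of $X\times W$ such that, for all $B_0\in\mathcal B$, the fibres of $\tilde X\to\tilde X_{B_0}$ and $\tilde W\to\tilde W_{B_0}$ have the generic dimension at $(a',b')$ and at $(e^{a'},e^{b'})$. This is a nonempty Zariski open condition on $X\times W$.

Let $S$ be the locus of $(e^{a'},e^{b'})$ over $K$, and let $B=B(S)$. This is the space of linear relations of $(a',b')$ modulo $K$. Suppose $B\neq0$. As $A'$ is strong,
\begin{equation}\label{eq-strong}
\td(a',b'/K)+\dim S\geq\delta(A)+r+n-|B|=\dim\tilde X+\dim\tilde W-|B|.
\end{equation}
Take $S_0$ from Fact \ref{fact-ZP}, and put $B_0=B(S_0)\subset B$. If $B_0=0$, then $\dim S\leq\dim\tilde W-|B|$. Also $\td(a',b'/K)<\dim\tilde X$, because $(a,b)$ is linearly independent over $K$. This contradicts \eqref{eq-strong}. If $B_0\neq0$, then
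$$\td(a',b'/K)\leq\dim\tilde X-\dim\tilde X_{B_0},\qquad\dim S\leq\dim\tilde W-\dim\tilde W_{B_0}+|B_0|-|B|.$$
Since $\delta\geq1$ on subspaces other than $K$, we have $\dim\tilde X_{B_0}+\dim\tilde W_{B_0}>|B_0|$. This again contradicts \eqref{eq-strong}. Hence $B=0$, as required.
\end{proof}

\subsection{Exponential equations with a parameter}

\begin{cor}\label{cor-one}
The complex field expanded by all the relations \eqref{eq-intro} is quasiminimal. In particular, consider a finite system of such equations and of polynomial equations in $(t,z)\in\C\times\C^n$. If it has a solution for uncountably many $t$, then it has a solution for all but countably many $t$.
\end{cor}

\begin{proof}
All these relations are definable on the first sort of the structure of Theorem \ref{thmA}.
\end{proof}

Thus, whenever such a system implicitly defines a germ of an exponentially algebraic function of $t$, it is solvable over the whole $t$-plane apart from a countable set. On the second sort, Theorem \ref{thmA} shows in the same way that the complex field with all the relations $P(\log w_1,\ldots,\log w_r)=0$ is quasiminimal, where $P$ is a polynomial and any branches of the logarithms are allowed. For linear $P$, this is the quasiminimality of complex powers proved in \cite{GK}.

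\end{document}
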